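\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=2.5cm]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\C}{\mathcal C}
\newcommand{\Q}{\mathcal Q}
\newcommand{\D}{\mathcal D}
\newcommand{\U}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Persistence of the first-order transition in the random field Ising model without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
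\maketitle

\begin{abstract}
We prove that in dimensions three and higher, the low temperature first-order transition of the Ising model survives weak quenched disorder of arbitrary distribution. The random field is not assumed to be symmetric or integrable, and the couplings may also be random. We show that phases coexist at exactly one value of the uniform external field. The main tool is a Peierls inequality which holds for all values of that field at once. We also apply the result to the condensation of a lattice gas among random impurities.
\end{abstract}

\section{Introduction}
Imry and Ma \cite{IM75} predicted that a weak random field destroys the first-order transition of the Ising model in dimensions $d\le2$, and leaves it in place when $d\ge3$. The first half of this prediction is a theorem of Aizenman and Wehr \cite{AW}. The second half was supported by the contour estimates of \cite{Cha,FFS}, and then proved by Imbrie \cite{Imb} for ground states and by Bricmont and Kupiainen \cite{BK} at low temperature. Recently, Ding and Zhuang \cite{DZ} found a short proof for Gaussian fields, which Ding, Liu and Xia \cite{DLX} extended to all subcritical temperatures.

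The existence results just quoted all assume that the law of the field is symmetric and has tails at most Gaussian. Symmetry enters twice. It tells in advance that the transition takes place at zero uniform field, and it makes the free energies of the two phases inside a contour equal in law. In \cite{DZ}, for instance, the central step is to reverse the sign of the field inside the contour.

This symmetry is not part of the Imry--Ma heuristics, nor is it needed in \cite{AW}. It is also absent from one of the standard physical realizations of the model, a fluid in a random porous matrix \cite{dG,Mar,Pit}. A renormalization approach to disordered models without symmetry was outlined by Zahradn\'{\i}k \cite{Zah}. However, we know of no complete proof that the transition persists, even for a field taking two values with unequal probabilities.

In this article we give such a proof, for every weak disorder. We consider spins $\sigma_x=\pm1$ on $\Z^d$, $d\ge3$, at inverse temperature $\beta<\infty$, with formal Hamiltonian
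\begin{equation}\label{eq:H}
-\sum_{\{x,y\}:\,x\sim y}J_{xy}\sigma_x\sigma_y-\sum_x(\eta_x+t)\sigma_x .
\end{equation}
Here $t\in\R$ is the uniform field. The environment is generated by i.i.d.\ variables $(\omega_x)$: the field $\eta_x\in\R$ and the couplings $J_{x,x+e_i}\in[0,2]$ are fixed measurable functions of $(\omega_{x+z})_{z\in\{-1,0,1\}^d}$. We call a site $x$ \emph{regular} if $|\eta_x|\le\eps$ and $|J_{xy}-1|\le\eps$ for all $y\sim x$. Our only assumption is
\begin{equation}\label{eq:weak}
\P(0\text{ is not regular})\le\eps .\tag{$W_\eps$}
\end{equation}
For $J\equiv1$ and any i.i.d.\ field, it holds once the field is multiplied by a small enough constant. We prove in Theorem \ref{thm:main} that if $\eps$ is small and $\beta$ is large, in terms of $d$ only, there is exactly one value $t_c$ at which the Gibbs measure is not unique. There, the magnetization jumps from nearly $-1$ to nearly $1$.

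The proof does not need to know where $t_c$ is. It replaces $\eta$ by a bounded field $\kappa$, obtained by recording the value of $t$ at which each spin turns on average. At zero temperature, $\kappa$ is the subgradient arising in total variation denoising of $\eta$ (see \cite{CD} and Remark \ref{rem:rof}), a discrete variational curvature of the kind studied in \cite{Bar}. The technique of controlling all level sets of a denoised function through the stability of this curvature is used in \cite{CDPP,IM}. Our main new ingredient is a positive temperature substitute for the identity between the perimeter of a level set and the integral of its curvature.

\subsection{Preliminaries}
We work on $\Z^d$, or on the torus $\T=(\Z/L\Z)^d$ with $L=2^K\ge16$. On $\T$ the environment is built in the same way from i.i.d.\ variables indexed by $\T$. We write $B_n(x)$ for the $\ell^\infty$ ball, $B_n=B_n(0)$, and $\partial A$ for the set of edges with exactly one endpoint in $A$. Sums are abbreviated as $f(A)=\sum_{x\in A}f_x$ and $J(\partial A)=\sum_{e\in\partial A}J_e$. Constants $c,C,C_i$ depend only on $d$.

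\paragraph{Some facts on ferromagnetic measures.}
For a finite set $\Lambda$ and spins $\xi$ outside it, $\mu^\xi_{\Lambda,t}$ denotes the Gibbs distribution of \eqref{eq:H} in $\Lambda$ with boundary condition $\xi$. For $\Lambda=\T$ there is no boundary condition and we write $\mu_{\T,t}$. Stochastic domination is denoted by $\preceq$. The following properties hold in every environment (see \cite[Section 4]{GHM} and \cite{Bov}).

\begin{prop}\label{prop:ferro}\
\begin{itemize}
\item (Markov property) Conditioned on the spins outside $\Lambda'\subset\Lambda$, the measure $\mu^\xi_{\Lambda,t}$ is the Gibbs distribution in $\Lambda'$ with those spins as boundary condition.
\item (FKG inequality) Increasing functions are positively correlated under $\mu^\xi_{\Lambda,t}$.
\item (Holley's criterion) Let $\mu,\mu'$ be two such measures on $\Lambda$, possibly with different environments, uniform fields and boundary conditions. Suppose that for all $x\in\Lambda$ and $\sigma\le\sigma'$, the local field $\sum_yJ_{xy}\sigma_y+\eta_x+t$ of the first is at most that of the second at $\sigma'$. Then $\mu\preceq\mu'$. In particular, $\mu^\xi_{\Lambda,t}$ increases with $\xi$ and $t$.
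\item As $\Lambda\uparrow\Z^d$, the measures $\mu^+_{\Lambda,t}$ decrease and the measures $\mu^-_{\Lambda,t}$ increase to Gibbs measures $\mu_t^+$ and $\mu_t^-$. The Gibbs measure is unique if and only if $\mu_t^+(\sigma_x=1)=\mu_t^-(\sigma_x=1)$ for all $x$.
\end{itemize}
\end{prop}

We also use the bounded differences inequality \cite{McD}. If $f$ is a function of $N$ independent variables, and changing one of them changes $f$ by at most $b$, then
\begin{equation}\label{eq:mcd}
\P(f-\E f>\lambda)\le\exp\left(-\frac{2\lambda^2}{Nb^2}\right)\quad\text{for }\lambda>0.
\end{equation}

\paragraph{Droplets and their boundaries.}
The sets to which we apply the Peierls argument are the following.

\begin{definition}
A set $A\subset\T$ is a \emph{droplet} of $\sigma$ if $\sigma_x=1$ and $\sigma_y=-1$ whenever $x\in A$, $y\notin A$ and $x\sim y$. Let $C_0=8(d+1)$. For $n\ge1$, we denote by $\C_n(x)$ the family of sets $A\subset\T$ with $|\partial A|=n$ for which some walk of length at most $C_0n$, started at $x$, visits all endpoints of edges of $\partial A$.
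\end{definition}

The family $\C_n(x)$ is closed under taking complements. A member is determined, up to complement, by a walk and a subset of the edges touching that walk, so
\begin{equation}\label{eq:count}
|\C_n(x)|\le e^{C_1n}.
\end{equation}
The next lemma adapts to the torus a standard parity argument, see \cite{Tim}.

\begin{lemma}\label{lem:top}
Let $A$ and $\T\setminus A$ be connected, $x\in A$, $y\notin A$ and $n=|\partial A|$. Then $A\in\C_n(x)\cup\C_n(y)$. Moreover, either $n>L/16$, or one of $A$ and $\T\setminus A$ has $\ell^\infty$ diameter at most $4n$.
\end{lemma}
\begin{proof}
Call two edges adjacent if they lie on a common unit square, and let $\Gamma$ be a component of $\partial A$ for this relation, with $j$ edges. Like $\partial A$, it meets every unit square in an even number of edges. Taking one square for each link of a spanning tree of $\Gamma$, we see that $\Gamma$ lies in a connected subgraph with at most $4j$ edges. Its endpoints are therefore visited by a closed walk of length at most $8j$.

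Suppose that $j\le L/16$ for some component. Then $\Gamma$ lies in a cube $P$ of side $4j+1$, and we can identify a neighborhood of $P$ with a subset of $\Z^d$. Unit squares generate the cycles of $\Z^d$, so $\Gamma=\partial S$ for some $S\subset\Z^d$. Since $\Z^d\setminus P$ is connected, we may take $S\subset P$. As $A$ and its complement are connected and $\partial S\subset\partial A$, the set $S$ equals one of them. Hence $j=n$ and $P$ contains $x$ or $y$. From that point, a walk of length at most $4dn+8n$ visits all the endpoints.

Otherwise $n>L/16$ and there are at most $16n/L$ components. Each can be reached from any site in at most $dL/2$ steps, which gives a walk of length at most $8dn+8n$.
\end{proof}

\paragraph{Dyadic approximation.}
We use the coarse-graining of \cite{FFS}. For $0\le k\le K$, let $\Q_k$ be the partition of $\T$ into dyadic cubes of side $2^k$. The \emph{parent} of $Q\in\Q_k$, $k<K$, is the cube of $\Q_{k+1}$ containing it. We say that $Q$ is \emph{near} $A$ if its parent contains an endpoint of an edge of $\partial A$.

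\begin{lemma}\label{lem:dyadic}
For every $A\subset\T$ there are families $\D_k\subset\Q_k$, $0\le k<K$, of cubes near $A$, such that $|\D_k|\le2^{d+2}\,2^{-k(d-1)}|\partial A|$ and
\[
|f(A)|\le\sum_{k<K}\sum_{Q\in\D_k}|f(Q)|\quad\text{whenever }f(\T)=0 .
\]
\end{lemma}
\begin{proof}
Let $A_k$ be the union of the $Q\in\Q_k$ with $|A\cap Q|>|Q|/2$, and let $\D_k$ consist of the cubes of $\Q_k$ contained in $A_k\Delta A_{k+1}$. Since $A_0=A$ and $A_K\in\{\emptyset,\T\}$, the inequality follows by telescoping.

Let $P$ be the parent of some $Q\in\D_k$ and let $\ell=2^{k+1}$ be its side. Both $P\cap A$ and $P\setminus A$ have at least $2^{kd-1}$ sites. Join each ordered pair of sites of $P$ by changing one coordinate after another. Each edge is used at most $\ell^{d+1}$ times, so if $j$ edges of $\partial A$ lie inside $P$ we get
\[
\ell^d\,2^{kd-1}\le2|P\cap A|\,|P\setminus A|\le\ell^{d+1}j .
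\]
Thus $j\ge2^{k(d-1)}/4$. In particular $Q$ is near $A$, and the bound on $|\D_k|$ follows since a parent has $2^d$ children.
\end{proof}

\subsection{Organization of the paper}
We start with an example showing that, without symmetry, the sums of the field over contours are not the right quantities to estimate. We then introduce the curvature $\kappa$, prove the Peierls inequality, and show that $\kappa$ is stable under local changes of the environment.

Next, we combine these properties over all scales to bound the probability of droplets on the torus, uniformly in $t$. Passing to infinite volume, this bound excludes intermediate values of the magnetization and yields the phase diagram. We close with some particular cases and with the limits of the result.

\section{The symmetry matters: rare strong impurities}\label{sec:example}
The estimate of \cite{Cha,FFS} says that, for a weak centered Gaussian field, it is likely that $|\eta(A)|$ is small compared with $|\partial A|$ for all contours around a given site. One could hope to recover this in general by centering the field. The transition, however, can be arbitrarily far from $t=-\E\eta_0$.

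\begin{example}
Let $J\equiv1$, and let the $\eta_x$ be independent, equal to $\lambda>0$ with probability $\eps$ and to $0$ otherwise. Then \eqref{eq:weak} holds for every $\lambda$. At a site with $\eta_x=0$ the local field lies in $[t-2d,t+2d]$, and at the other sites it is larger. Hence
\begin{align*}
\E\mu_t^+(\sigma_0=1)&\le\eps+e^{-2\beta}&&\text{for }t\le-2d-1,\\
\E\mu_t^-(\sigma_0=1)&\ge1-e^{-2\beta}&&\text{for }t\ge2d+1 .
\end{align*}
The passage from one phase to the other must then take place in $|t|\le2d+1$. If $\eps\lambda\ge2d+2$, the mean of $\eta_0+t$ is at least $1$ in this whole range, so its sum over a large cube is of the order of the volume. Reversing the field inside a contour does not help either, since the reversed field has a different law for every $t$.
\end{example}

The reason is that an impurity acts on its neighbors only through its own spin, and this action saturates as $\lambda$ grows. We therefore look for a field that measures the force transmitted through the bonds.

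\section{Curvature and a Peierls inequality}\label{sec:curv}
Fix an environment, a finite set $\Lambda$ and a boundary condition $\xi$. For $x\in\Lambda$, the function $F_x(t)=\mu^\xi_{\Lambda,t}(\sigma_x=1)$ is a distribution function with exponential tails.

\begin{definition}
The \emph{threshold} of $x$ is the mean of $F_x$, that is,
\begin{equation}\label{eq:theta}
\theta_x=s+\int_s^\infty(1-F_x)\dd t-\int_{-\infty}^sF_x\dd t ,
\end{equation}
which does not depend on $s\in\R$. The \emph{curvature} is $\kappa_x^{\Lambda,\xi}=\eta_x+\theta_x$. For $\Lambda=\T$ we simply write $\kappa_x$.
\end{definition}

Note that the curvature does not depend on $t$. To compute with it, let $N_A^\pm$ be the number of sites of $A$ with spin $\pm1$, and write $\av{\cdot}_t$ for expectation under $\mu_t=\mu^\xi_{\Lambda,t}$. For any nonempty event $V$,
\begin{equation}\label{eq:der}
\frac{\mathrm d}{\mathrm dt}\log\mu_t(V)=2\beta\big(\av{N_\Lambda^+\mid V}_t-\av{N_\Lambda^+}_t\big).
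\end{equation}
Applying this to the two constant configurations and integrating, we obtain
\begin{equation}\label{eq:int}
2\beta\int_s^\infty\av{N_\Lambda^-}_t\dd t=-\log\mu_s(\sigma\equiv1),\qquad
2\beta\int_{-\infty}^s\av{N_\Lambda^+}_t\dd t=-\log\mu_s(\sigma\equiv-1).
\end{equation}
Integration over a uniform field is also a key tool in the study of the planar model in \cite{AP,AHP}.

\begin{lemma}\label{lem:basic}
The curvature satisfies
\begin{equation}\label{eq:sum}
\kappa^{\Lambda,\xi}(\Lambda)=-\sum_{x\in\Lambda,\;y\notin\Lambda,\;x\sim y}J_{xy}\xi_y .
\end{equation}
If $A\subset\Lambda$, and $\xi^\pm$ equals $\xi$ outside $\Lambda$ and $\pm1$ on $\Lambda\setminus A$, then on $A$ we have
\begin{equation}\label{eq:sandwich}
\kappa^{A,+}\le\kappa^{A,\xi^+}\le\kappa^{\Lambda,\xi}\le\kappa^{A,\xi^-}\le\kappa^{A,-}.
\end{equation}
In particular $\kappa(\T)=0$, $|\kappa^{\Lambda,\xi}(A)|\le J(\partial A)$ and $|\kappa_x^{\Lambda,\xi}|\le4d$.
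\end{lemma}
\begin{proof}
By \eqref{eq:theta} and \eqref{eq:int} with $s=0$,
\[
2\beta\,\theta(\Lambda)=\log\frac{\mu_0(\sigma\equiv-1)}{\mu_0(\sigma\equiv1)}=-2\beta\Big(\eta(\Lambda)+\sum_{x\in\Lambda,\;y\notin\Lambda,\;x\sim y}J_{xy}\xi_y\Big),
\]
which is \eqref{eq:sum}. The Markov property and monotonicity in the boundary condition order the five functions $F_x$ involved in \eqref{eq:sandwich}, and increasing $F_x$ decreases $\theta_x$. The last claims follow since $\kappa^{A,\mp}(A)=\pm J(\partial A)$.
\end{proof}

We come to the inequality on which the rest of the article is based.

\begin{theorem}\label{thm:peierls}
For every environment on $\T$, every $A\subset\T$, $\beta>0$ and $s\in\R$,
\begin{equation}\label{eq:peierls}
\mu_{\T,s}(A\text{ is a droplet})\le\exp\big(-2\beta\,[J(\partial A)-\kappa(A)]\big).
\end{equation}
\end{theorem}
\begin{proof}
Write $\mu_t=\mu_{\T,t}$. Let $I$ be the set of sites of $A$ with a neighbor outside $A$, and $O$ the set of sites outside $A$ with a neighbor in $A$. Consider the increasing event $U=\{\sigma\equiv1\text{ on }I\}$ and the decreasing event $D=\{\sigma\equiv-1\text{ on }O\}$. Then $A$ is a droplet exactly on $U\cap D$. Let $A^\pm=\{\sigma\equiv\pm1\text{ on }A\}$. We estimate the two integrals in
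\begin{equation}\label{eq:thetaA}
\theta(A)=s|A|+\int_s^\infty\av{N_A^-}_t\dd t-\int_{-\infty}^s\av{N_A^+}_t\dd t .
\end{equation}

By FKG, $\av{N_A^-}_t\ge\av{N_A^-\mid U}_t$. Given $U$, the spins in $A\setminus I$ have law $\mu^+_{A\setminus I,t}$, so \eqref{eq:int} gives
\begin{equation}\label{eq:first}
2\beta\int_s^\infty\av{N_A^-}_t\dd t\ge-\log\mu_s(A^+\mid U).
\end{equation}

For the second integral, FKG shows that conditioning on $D$ lowers the probability of $\sigma_x=1$ at every site. Together with \eqref{eq:der}, this yields
\[
\av{N_A^+}_t-\av{N_A^+\mid D}_t\le\av{N_\T^+}_t-\av{N_\T^+\mid D}_t=-\frac1{2\beta}\frac{\mathrm d}{\mathrm dt}\log\mu_t(D).
\]
We have $\mu_t(D)\to1$ as $t\to-\infty$, and given $D$ the spins in $A$ have law $\mu^-_{A,t}$. Integrating and using \eqref{eq:int} again,
\begin{equation}\label{eq:second}
2\beta\int_{-\infty}^s\av{N_A^+}_t\dd t\le-\log\mu_s(D)-\log\mu_s(A^-\mid D)=-\log\mu_s(A^-\cap D).
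\end{equation}

Finally, reversing the spins in $A$ maps $A^+\cap D$ onto $A^-\cap D$ and changes the energy by a constant. Therefore
\[
\mu_s(A^-\cap D)=\mu_s(A^+\cap D)\,\exp\big(2\beta[J(\partial A)-\eta(A)-s|A|]\big).
\]
By the Markov property, $\mu_s(A^+\cap D)=\mu_s(U\cap D)\,\mu_s(A^+\mid U)$. Inserting these identities, \eqref{eq:first} and \eqref{eq:second} in \eqref{eq:thetaA}, the terms $s|A|$ and $\log\mu_s(A^+\mid U)$ cancel and we are left with
\[
2\beta\,\theta(A)\ge\log\mu_s(U\cap D)+2\beta\,[J(\partial A)-\eta(A)] .\qedhere
\]
\end{proof}

\begin{remark}\label{rem:rof}
Let $u$ minimize $\sum_{\{x,y\}}J_{xy}|u_x-u_y|+\frac12\sum_x(u_x-\eta_x)^2$ on $\T$. The level set $\{u>-t\}$ is the set of plus spins of a ground state at field $t$, see \cite{CD}. Hence $\theta\to-u$ and $\kappa\to\eta-u$ as $\beta\to\infty$, and \eqref{eq:peierls} reduces to the fact that these level sets satisfy $J(\partial A)=\kappa(A)$. We will not use this limit.
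\end{remark}

To take advantage of \eqref{eq:peierls}, we need to know that $\kappa$ behaves like a centered and weakly dependent field. The next two lemmas give what is required, for any law of the environment. In both, $W$ is a finite subset of $\Z^d$ or a subset of $\T$, possibly $\T$ itself.

\begin{lemma}\label{lem:mean}
If $\rho\ge1$ is an integer and $B_\rho(x)\subset W$, then
\begin{equation}\label{eq:mean}
\E\kappa_x^{W,-}\le\frac{4d}{\rho},\qquad\E\kappa_x^{W,+}\ge-\frac{4d}{\rho}.
\end{equation}
In any environment in which all sites of $W$ are regular, we have moreover
\begin{equation}\label{eq:regular}
\kappa_x^{W,-}\le\frac{4d}{\rho}+(2d+2)\eps,\qquad\kappa_x^{W,+}\ge-\frac{4d}{\rho}-(2d+2)\eps .
\end{equation}
\end{lemma}
\begin{proof}
We treat the minus boundary condition, the other being analogous. Let $P$ be a cube of side $\rho$, or $P=\T$ if we are on the torus and $\rho\ge L$. In both cases $|\partial P|\le2d|P|/\rho$. For $z\in P$ the cube $P+x-z$ lies in $W$, so \eqref{eq:sandwich} and translation invariance give $\E\kappa_x^{W,-}\le\E\kappa_z^{P,-}$. Averaging over $z$ and using \eqref{eq:sum}, we get $\E\kappa_x^{W,-}\le\E J(\partial P)/|P|\le4d/\rho$.

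This bound applies in particular to the pure model $\eta\equiv0$, $J\equiv1$. If all sites of $W$ are regular, the local fields differ from those of the pure model by at most $(2d+1)\eps$. By Holley's criterion, $\mu^-_{W,t}$ then dominates the pure measure at field $t-(2d+1)\eps$. So $\theta_x$ exceeds the pure threshold by at most $(2d+1)\eps$, and \eqref{eq:regular} follows since $|\eta_x|\le\eps$.
\end{proof}

\begin{lemma}\label{lem:stab}
For $Q\subset W$, changing one variable $\omega_y$ changes each of $\kappa^{W,+}(Q)$ and $\kappa^{W,-}(Q)$ by at most a constant $C_2$.
\end{lemma}
\begin{proof}
Let $S=B_2(y)$. The change affects only fields in $S$ and couplings with both endpoints in $S$. Let $\xi$ be the boundary condition under consideration and apply \eqref{eq:sandwich} with $\Lambda=W$ and $A=W\setminus S$. On $A$, both the old and the new curvature lie between $\kappa^{A,\xi^+}$ and $\kappa^{A,\xi^-}$, and these two functions are not affected by the change. By \eqref{eq:sum},
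\[
\sum_{x\in A}\big(\kappa_x^{A,\xi^-}-\kappa_x^{A,\xi^+}\big)\le2J(\partial S)\le4|\partial S| .
\]
On $S$ we use $|\kappa_x^{W,\xi}|\le4d$. The total change is thus at most $4|\partial S|+8d|S|$.
\end{proof}

\section{Droplets on the torus}\label{sec:torus}
From now on we assume $d\ge3$ and \eqref{eq:weak} with $\eps\le1/8$. Our goal is to show that $J(\partial A)-\kappa(A)$ is comparable to $|\partial A|$ for all sets in $\C_n(x)$, with high probability.

We have $|\kappa(Q)|\le4d\,2^{k(d-1)}$ for every $Q\in\Q_k$, and we will improve on this by a factor which is summable in $k$. Set
\[
a_k=a\,2^{-k/(2d+4)},\qquad\rho_k=\left\lceil\frac{16d\,2^k}{a_k}\right\rceil,
\]
where $a>0$ is fixed by the condition
\begin{equation}\label{eq:a}
(2^{d+2}+4d)\sum_{k\ge0}a_k=\frac18 .
\end{equation}
For $Q\in\Q_k$, let $W=W(Q)$ be the union of the balls $B_{\rho_k}(x)$ with $x\in Q$, and define
\[
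X_Q=\max\big\{\kappa^{W,-}(Q),\,-\kappa^{W,+}(Q)\big\}.
\]
By \eqref{eq:sandwich} we have $|\kappa(Q)|\le X_Q$. The advantage of $X_Q$ is that it is local. It depends only on the variables $\omega_y$ in the set $W^*(Q)$ of sites within $\ell^\infty$ distance $2$ of $W(Q)$, which is a cube of side at most $4\rho_k$.

\begin{definition}
A cube $Q\in\Q_k$ is \emph{bad} if $X_Q>a_k2^{k(d-1)}$, or if $k=0$ and the site of $Q$ is not regular.
\end{definition}

\begin{lemma}\label{lem:bad}
A cube of $\Q_k$ is bad with probability at most $q_k(\eps)$, where the numbers $q_k(\eps)$ depend only on $d$, $k$ and $\eps$, and satisfy
\[
q_k(\eps)\le C\exp(-c\,2^{k/2}),\qquad\lim_{\eps\to0}q_k(\eps)=0\quad\text{for each }k .
\]
\end{lemma}
\begin{proof}
By \eqref{eq:mean}, the expectations of $\kappa^{W,-}(Q)$ and $-\kappa^{W,+}(Q)$ are at most $2^{kd}\,4d/\rho_k\le a_k2^{k(d-1)}/4$. We apply \eqref{eq:mcd} and Lemma \ref{lem:stab} with $N\le(4\rho_k)^d$ and $\lambda=a_k2^{k(d-1)}/2$. Since
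\begin{equation}\label{eq:dimension}
\frac{a_k^2\,2^{2k(d-1)}}{\rho_k^d}\ge c\,a_k^{d+2}\,2^{k(d-2)}=c\,a^{d+2}\,2^{k(d-5/2)}\ge c\,a^{d+2}\,2^{k/2},
\end{equation}
we obtain the first bound for $k\ge1$. For $k=0$ it is trivial if $C$ is large.

If $(2d+2)\eps\le a_k2^{-k-1}$ and all sites of $W$ are regular, then $Q$ is not bad, by \eqref{eq:regular}. For such $\eps$, the probability of being bad is therefore also at most $(4\rho_k)^d\eps$.
\end{proof}

\begin{remark}
Inequality \eqref{eq:dimension} is the only place where $d\ge3$ is needed. It is the Imry--Ma comparison between surface energy and volume fluctuations, with some room left for the window $W(Q)$ being larger than $Q$.
\end{remark}

\begin{lemma}\label{lem:good}
Let $|\partial A|=n$, and assume that for each $k<K$ at most $a_k2^{-k(d-1)}n$ cubes of $\Q_k$ are bad and near $A$. Then $J(\partial A)-\kappa(A)\ge n/2$.
\end{lemma}
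\begin{proof}
We apply Lemma \ref{lem:dyadic} to $\kappa$. The cubes of $\D_k$ that are not bad contribute at most $2^{d+2}a_kn$. The bad ones contribute at most $4d\,a_kn$, by the bound $|\kappa(Q)|\le4d\,2^{k(d-1)}$. Hence $|\kappa(A)|\le n/8$ by \eqref{eq:a}.

The endpoints of edges of $\partial A$ are cubes of $\Q_0$ near $A$. So at most $2d\,a_0n\le n/16$ of these edges have an endpoint that is not regular, and the others have coupling at least $7/8$. This gives $J(\partial A)\ge3n/4$.
\end{proof}

It remains to check that no boundary can pass near many bad cubes. We do so with a counting argument of the type used for greedy lattice animals \cite{CGGK}.

\begin{theorem}\label{thm:droplets}
Let $d\ge3$ and $\delta\in(0,1)$. There exist $\eps_0>0$, $\beta_0<\infty$ and numbers $b_n\ge0$ with $\sum_nb_n\le\delta$, all depending only on $d$ and $\delta$, with the following property. If $(W_{\eps_0})$ holds and $\beta\ge\beta_0$, then for all $L$, $t\in\R$, $x\in\T$ and $n\ge1$,
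\begin{equation}\label{eq:droplets}
\E\,\mu_{\T,t}\big(\text{some }A\in\C_n(x)\text{ is a droplet}\big)\le b_n .
\end{equation}
\end{theorem}
\begin{proof}
Let $E_{k,n}$ be the event that, for some $A\in\C_n(x)$, more than $a_k2^{-k(d-1)}n$ cubes of $\Q_k$ are bad and near $A$. For a given $Q\in\Q_k$, at most $(9\rho_k)^d$ cubes $Q'\in\Q_k$ satisfy $W^*(Q)\cap W^*(Q')\ne\emptyset$. Put
\[
N_k=\frac{(9\rho_k)^d\,2^{k(d-1)}}{a_k}\le C\,2^{Ck},\qquad m=\left\lceil\frac{n}{N_k}\right\rceil .
\]
On $E_{k,n}$, a greedy selection gives $m$ bad cubes near $A$ whose sets $W^*$ are pairwise disjoint. The walk associated with $A$ visits the parent of each of them. Ordering the cubes along the walk, we find sites $y_1,\dots,y_m$ in their parents such that, with $y_0=x$, the graph distances between consecutive sites add up to at most $C_0n\le C_0N_km$.

The number of vectors in $\Z^M$ with $\ell^1$ norm at most $R$ is bounded by
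\[
2^M\binom{\lfloor R\rfloor+M}{M}\le\big(2e(1+R/M)\big)^M .
\]
Taking $M=dm$, there are at most $(2e(1+C_0N_k))^{dm}$ such sequences of sites, and each gives $2^{dm}$ choices of cubes. Cubes with disjoint sets $W^*$ are bad independently of each other. Therefore
\[
\P(E_{k,n})\le w_k^{\lceil n/N_k\rceil},\qquad\text{where }w_k=\big(4e(1+C_0N_k)\big)^d\,q_k(\eps).
\]
By Lemma \ref{lem:bad} and dominated convergence, $\sum_{k\ge0}N_kw_k\to0$ as $\eps\to0$. We fix $\eps=\eps_0$ so that this sum is at most $\delta/8$. Then $w_k\le1/2$ for all $k$. As each value of $m$ comes from at most $2N_k$ values of $n$,
\[
\sum_{n\ge1}\sum_{k\ge0}w_k^{\lceil n/N_k\rceil}\le\sum_{k\ge0}4N_kw_k\le\frac\delta2 .
\]

If none of the events $E_{k,n}$, $k<K$, occurs, Lemma \ref{lem:good} and Theorem \ref{thm:peierls} show that each $A\in\C_n(x)$ is a droplet with probability at most $e^{-\beta n}$. In view of \eqref{eq:count}, the estimate \eqref{eq:droplets} holds with
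\[
b_n=\sum_{k\ge0}w_k^{\lceil n/N_k\rceil}+e^{(C_1-\beta_0)n},
\]
and it is enough to take $\beta_0$ large.
\end{proof}

\section{Behavior in infinite volume}\label{sec:infinite}
We now turn \eqref{eq:droplets} into a description of the Gibbs measures on $\Z^d$. Throughout the section we fix $\delta\in(0,1/2)$ and work under the assumptions of Theorem \ref{thm:droplets}. The functions
\[
p^\pm(t)=\E\,\mu_t^\pm(\sigma_0=1)
\]
are nondecreasing, and $p^-\le p^+$. By a \emph{cluster} we mean a maximal connected set on which the spin is constant.

\subsection{Fields of uniqueness}
Let $\U=\{t:\,p^-(t)=p^+(t)\}$. For $t\in\U$ there is almost surely a single Gibbs measure $\mu_t$, and we put $\nu_t=\E\mu_t$.

\begin{lemma}\label{lem:ae}
The complement of $\U$ has Lebesgue measure zero.
\end{lemma}
\begin{proof}
By \eqref{eq:theta} and \eqref{eq:mean},
\begin{equation}\label{eq:gap}
\E\int_\R\big(\mu^+_{B_n,t}(\sigma_0=1)-\mu^-_{B_n,t}(\sigma_0=1)\big)\dd t=\E\big(\kappa_0^{B_n,-}-\kappa_0^{B_n,+}\big)\le\frac{8d}n .
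\end{equation}
The left hand side is at least $\int(p^+-p^-)\dd t$, and $n$ is arbitrary.
\end{proof}

\begin{prop}\label{prop:dichotomy}
Let $t\in\U$, and let $\pi_\pm$ be the $\nu_t$-probability that the origin belongs to an infinite cluster of spin $\pm1$. Then one of $\pi_+$ and $\pi_-$ is zero, and the other is at least $1-\delta$.
\end{prop}
\begin{proof}
Let $V_R^\pm(x)$ be the event that $x$ is joined to a site at $\ell^\infty$ distance $R$ by a path of spins $\pm1$ in $B_R(x)$. The event $V^+_R(x)$ is increasing, $V^-_R(x)$ is decreasing, and $\nu_t(V_R^\pm(0))\to\pi_\pm$ as $R\to\infty$. We fix $n>R$, and work on a torus with $L$ large compared to $n$. Let $y=(L/2,0,\dots,0)$.

Suppose that the cluster $S$ of the origin in $\T$ does not contain $y$. Let $A$ be the complement of the connected component of $y$ in $\T\setminus S$. Both $A$ and its complement are connected, and every edge of $\partial A$ has exactly one endpoint in $S$. Hence $A$ or its complement is a droplet. By Lemma \ref{lem:top}, both belong to $\C_j(0)$ or both belong to $\C_j(y)$, where $j=|\partial A|$.

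If neither $V_R^+(0)$ nor $V_R^-(0)$ occurs, then $A\subset B_{R-1}$ and $j$ is bounded in terms of $R$. For large $L$ this excludes $A\in\C_j(y)$, so this event has averaged probability at most $\delta$ by \eqref{eq:droplets}. Conditioning on the spins outside $B_n$ and using monotonicity, we get
\begin{equation}\label{eq:sumprob}
\E\mu^+_{B_n,t}(V_R^+(0))+\E\mu^-_{B_n,t}(V_R^-(0))\ge1-\delta .
\end{equation}

If instead $V_R^+(0)$ and $V_R^-(y)$ both occur, then $A$ contains the cluster of $0$ and its complement contains that of $y$. Both sets have diameter at least $R$, so $j\ge R/4$ by Lemma \ref{lem:top}. Given the spins outside $B_n(0)\cup B_n(y)$, the configurations in the two balls are independent. The environments of the two balls are independent as well. Monotonicity and \eqref{eq:droplets} then give
\begin{equation}\label{eq:prodprob}
\E\mu^-_{B_n,t}(V_R^+(0))\cdot\E\mu^+_{B_n,t}(V_R^-(0))\le\E\mu_{\T,t}\big(V_R^+(0)\cap V_R^-(y)\big)\le2\sum_{j\ge R/4}b_j .
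\end{equation}

The outer terms of \eqref{eq:sumprob} and \eqref{eq:prodprob} do not depend on $L$. Letting first $n\to\infty$, using $t\in\U$, and then $R\to\infty$, we conclude that $\pi_++\pi_-\ge1-\delta$ and $\pi_+\pi_-=0$.
\end{proof}

\subsection{The transition}
To pass from almost every $t$ to all values but one, we use a classical percolation criterion, whose proof we recall.

\begin{lemma}\label{lem:unique}
In any environment, if $\mu_t^-$ gives probability zero to the existence of an infinite minus cluster, then $\mu_t^-=\mu_t^+$. The same holds with the signs exchanged.
\end{lemma}
\begin{proof}
Let $Z_n$ be the union of $\Z^d\setminus B_n$ and of all paths of minus spins in $B_n$ that start next to it. Let $\Lambda_n$ be the set of sites at graph distance at least $2$ from $Z_n$. The sites just outside $\Lambda_n$ have spin $1$, and the event $\{\Lambda_n=\Lambda\}$ depends only on the spins outside $\Lambda$. Hence
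\[
\mu_t^-(\sigma_x=1)\ge\sum_{\Lambda\ni x}\mu_t^-(\Lambda_n=\Lambda)\,\mu^+_{\Lambda,t}(\sigma_x=1)\ge\mu_t^-(x\in\Lambda_n)\,\mu_t^+(\sigma_x=1).
\]
Since minus clusters are finite, $\mu_t^-(x\in\Lambda_n)\to1$ as $n\to\infty$.
\end{proof}

We can now state and prove the main result.

\begin{theorem}\label{thm:main}
Let $d\ge3$ and $\delta\in(0,1/2)$. There exist $\eps_0>0$ and $\beta_0<\infty$, depending only on $d$ and $\delta$, such that for every environment law satisfying $(W_{\eps_0})$ and every $\beta\ge\beta_0$ there is a nonrandom $t_c\in\R$ with the following properties.
\begin{enumerate}
\item Almost surely, the model \eqref{eq:H} has exactly one Gibbs measure for every $t\ne t_c$.
\item Almost surely, $\mu^+_{t_c}\ne\mu^-_{t_c}$.
\item We have $\E\mu_t^+(\sigma_0=1)\ge1-\delta$ for $t\ge t_c$, and $\E\mu_t^-(\sigma_0=-1)\ge1-\delta$ for $t\le t_c$.
\end{enumerate}
\end{theorem}
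\begin{proof}
By Proposition \ref{prop:dichotomy}, $\U$ is the disjoint union of the sets $\U_\pm$ on which $\pi_\pm\ge1-\delta$. The common value of $p^+$ and $p^-$ is at least $1-\delta$ on $\U_+$ and at most $\delta$ on $\U_-$. By monotonicity, $\U_-$ lies to the left of $\U_+$. The local field at the origin is within $4d$ of $\eta_0+t$, so $p^\pm(t)$ tend to $0$ as $t\to-\infty$ and to $1$ as $t\to\infty$. Since $\U$ is dense by Lemma \ref{lem:ae}, both sets are nonempty and we may define
\[
t_c=\sup\U_-=\inf\U_+ .
\]

Choose $t_i\in\U_+$ with $t_i\downarrow t_c$. By Proposition \ref{prop:dichotomy} and translation invariance, almost surely none of the measures $\mu_{t_i}$ has an infinite minus cluster. For any $t>t_c$ we have $\mu_t^-\succeq\mu_{t_i}$ for some $i$, so $\mu_t^-$ has none either, and Lemma \ref{lem:unique} applies. The case $t<t_c$ is analogous, which proves the first claim.

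The third claim holds for $t\ne t_c$ by monotonicity. The function $p^+$ is nondecreasing, and it is the infimum of the continuous functions $t\mapsto\E\mu^+_{B_n,t}(\sigma_0=1)$. It is therefore right continuous, and $p^+(t_c)\ge1-\delta$. In the same way $p^-$ is left continuous, and $p^-(t_c)\le\delta$.

In particular, the event $\{\mu^+_{t_c}\ne\mu^-_{t_c}\}$ has positive probability. It is invariant under translations of the i.i.d.\ variables $\omega_x$, so it has probability one.
\end{proof}

\section{Remarks on particular models and on the range of the result}\label{sec:remarks}

\paragraph{Symmetric fields.}
If $(J,\eta)$ and $(J,-\eta)$ have the same law, then $-t_c$ has the same properties as $t_c$, and so $t_c=0$. In this case Theorem \ref{thm:main} contains the low temperature result of \cite{BK,DZ}, with no assumption on the tails. It applies, for example, to a small multiple of an i.i.d.\ Cauchy field.

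\paragraph{Position of the transition.}
In general $t_c$ is not explicit, but under \eqref{eq:weak} it satisfies $|t_c|\le C\eps^{1/d}$, whatever the size of the field at the irregular sites. To see this, take $\delta<1/8$ in Theorem \ref{thm:main}, and let $\eps\le\eps_0$ be small. Let $n\ge1$ be the largest integer with $(2n+1)^d\eps\le1/2$, and let $F^\pm(t)$ be the probability of $\sigma_0=1$ for the pure model in $B_n$ with boundary condition $\pm$.

For $t\ge0$ we have $F^+(t)\ge1/2$. So \eqref{eq:gap} gives $s\,(1/2-F^-(s))\le8d/n$ for every $s>0$, and in particular $F^-(32d/n)\ge1/4$. With probability at least $1/2$ all sites of $B_n$ are regular, and Holley's criterion then yields
\[
p^-\big(32d/n+(2d+1)\eps\big)\ge\frac18>\delta .
\]
It follows that $t_c\le32d/n+(2d+1)\eps\le C\eps^{1/d}$. The lower bound is analogous.

\paragraph{A lattice gas in a porous matrix.}
Let each site belong to a solid matrix independently with probability $\varrho$. We put $\chi_x=0$ on the matrix and $\chi_x=1$ elsewhere, and denote by $k_x$ the number of neighbors of $x$ in the matrix. A fluid occupies the remaining sites, with occupation numbers $n_x\in\{0,1\}$ and energy
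\[
-4\sum_{\{x,y\}:\,x\sim y}\chi_x\chi_y\,n_xn_y-2\sum_x\chi_x\,(h+w\,k_x)\,n_x .
\]
Here $h$ is the chemical potential and $w\in\R$ the attraction of the fluid to the matrix, as in \cite{Pit}. Substituting $n_x=(1+\sigma_x)/2$, and placing decoupled spins on the matrix, we obtain \eqref{eq:H} with
\[
J_{xy}=\chi_x\chi_y,\qquad\eta_x=(w-1)\,\chi_xk_x,\qquad t=h+2d .
\]
The spin reversal symmetry is lost unless $w=1$. A site is regular whenever neither it nor its neighbors belong to the matrix, so \eqref{eq:weak} holds with $\eps=(2d+1)\varrho$. By Theorem \ref{thm:main}, for $d\ge3$, a dilute matrix and low temperature, the fluid condenses discontinuously at exactly one chemical potential. The required bounds on $\varrho$ and $\beta$ do not depend on $w$.

\paragraph{Dimension and temperature.}
The restriction $d\ge3$ cannot be removed, since in the plane a weak Gaussian field already gives uniqueness \cite{AW}. The restriction on $\beta$, on the other hand, comes from the entropy bound \eqref{eq:count}. Theorem \ref{thm:peierls} itself holds at all temperatures. We have not proved that an asymmetric transition persists for every $\beta$ above the critical value of the pure model, as is known for Gaussian fields \cite{DLX}. Nor do we classify the Gibbs measures at $t_c$.

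\end{document}
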